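\documentclass[leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\G}{\mathsf{G}}
\newcommand{\Av}{\mathsf{P}}
\newcommand{\Ord}{\mathsf{O}}
\newcommand{\refl}{\mathsf{j}}
\newcommand{\Reach}{\mathcal{R}}
\newcommand{\cReach}{\overline{\mathcal{R}}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ini}{\mathrm{in}}
\newcommand{\fin}{\mathrm{f}}
\newcommand{\step}[1]{\smallskip\noindent\emph{#1}}

\title{Controllability of Planar Euler Flows\\ by One Arbitrarily Weak Point Vortex}
\author{Claude}
\date{Autonomous unpublished manuscript}

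\begin{document}
\maketitle

\begin{abstract}
We consider a two-dimensional perfect fluid stirred by a single point vortex whose path is the control. The circulation of the vortex is fixed and may be arbitrarily small compared with that of the fluid. In a disc, we prove that every bounded vorticity can be steered arbitrarily close to each of its rearrangements, and that the flow map can be made to approximate any measure-preserving transformation. In the plane, we prove the first statement for compactly supported vorticities of one sign. In contrast with finite systems of vortices, a long time is necessary in general, and the control cannot dominate the free dynamics. The proof rests on minimizing the angular impulse over the reachable set, on sorting the fluid inside small elliptic islands, and on a comparison principle. As an application, a randomly moving vortex almost surely homogenizes the vorticity in the disc along a sequence of times.
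\end{abstract}

\noindent\textbf{Keywords:} Euler equations, vortex--wave system, controllability, rearrangements, random stirring.\\
\textbf{MSC2020:} Primary 93B05, 35Q31; Secondary 76B47, 76B75.

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

The purpose of this article is to determine which states of a perfect fluid can be reached when the only actuator is one point vortex. We study the system
\begin{equation}\label{eq:system}
\partial_t\omega+\big(u+\gamma K(\cdot,z(t))\big)\cdot\nabla\omega=0,\qquad u(t,x)=\int_{\D}K(x,y)\,\omega(t,y)\,dy,
\end{equation}
where $\D$ is the unit disc or the plane and $K$ is its Biot--Savart kernel. The circulation $\gamma\neq0$ is fixed, and the path $z$ is the control. The vorticity $\omega$ is carried by an area-preserving flow, so it remains a rearrangement of its initial value. We show that, up to closure, this is the only restriction on the reachable states, however small $|\gamma|$ is. This holds for all bounded vorticities in the disc, and for compactly supported bounded vorticities of one sign in the plane.

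System \eqref{eq:system} is the vortex--wave system of Marchioro and Pulvirenti \cite{MP91} with a steered vortex. It is the continuum counterpart of $N$ point vortices driven by one additional vortex; see \cite{Sch} for the uncontrolled limit $N\to\infty$. For finite $N$, Dorsz and Glass \cite{DG} proved exact controllability in any time. Mertz, Nersesyan, and Rissel \cite{MNR} extended this to a large class of singular kernels and deduced exponential mixing under degenerate noise. Their work is the starting point of the present one. Boundary control of finitely many vortices is studied in \cite{AHY}.

In \cite{DG,MNR} the control vortex is placed at a small distance $\delta$ from a particle and gives it a velocity of order $\gamma/\delta$. All other interactions are then negligible, and the size of $\gamma$ plays no role. This mechanism is lost for a continuum. The kernel is locally integrable, so the mean speed that the vortex imparts to a region of unit area is $O(|\gamma|)$ wherever the vortex is placed. For small $\gamma$, the control is a small perturbation of the Euler dynamics at all times.

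The controllability theory of the Euler equations also relies on dominating the drift. This applies to boundary controls \cite{Cor}, to finite-dimensional forces \cite{AS,KNRT}, and to the Lagrangian results of \cite{GH,Ner}. These theorems hold in short times and in stronger topologies than ours, but their controls can be as large as needed. Controllability of linear transport equations by controls of unrestricted size is studied in \cite{KPS,AK}. In finite dimensions, small controls suffice if the drift is recurrent and a bracket condition holds \cite{Bon}. Recurrence is not available here, since even a shear flow winds a passive scalar into ever finer filaments. To our knowledge, no controllability result was known for \eqref{eq:system} with distributed vorticity, for any value of $\gamma$.

Our argument runs as follows. By moving quickly, the vortex imitates any nonnegative vorticity of total mass at most $\gamma$, if $\gamma>0$. This is Filippov's relaxation, as in \cite{DG}. We then minimize the angular impulse $\int|x|^2\omega\,dx$ over the reachable set. The free flow conserves this quantity, so it serves as a Lyapunov function in the manner of Jurdjevic and Quinn \cite{JQ}. Its use for the stability of radial vortices goes back to \cite{WP,MP85}, and extremal problems on weak closures of rearrangement classes appear in Shnirelman's work \cite{Shn}. A first variation shows that minimizing sequences become radial, but only weakly: different values of $\omega$ may remain finely interlaced. Three further ideas are needed.
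\begin{itemize}
\item A small perturbation of a shear flow creates elliptic islands in which the motion is periodic. Inside them a mixture can be separated, however fine it is, if one waits long enough. The mean ergodic theorem controls what happens outside the islands in the meantime.
\item Near the infimum, a thin annulus can be decoupled from the rest of the fluid at small cost and for an unlimited time, with the angular impulse of the rest exactly conserved. Together with the first idea, this drives every state strongly to its monotone radial rearrangement.
\item Approximate controllability cannot simply be run backwards, since the Euler flow amplifies errors. However, an error of the right sign can be cancelled exactly by the control. We arrange that all errors have this sign.
\end{itemize}

We also consider a vortex that moves at random. For passive scalars, stirring by a vortex in a circular container is Aref's model of chaotic advection \cite{Aref}, and exponential mixing by regularized random vortices was recently proved in \cite{Shi}. For the active scalar in \eqref{eq:system}, we obtain irreducibility and almost sure homogenization along a sequence of times, without a rate.

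\paragraph{Basic notation.} We write $\nabla^\perp=(-\partial_2,\partial_1)$, $\|\cdot\|_p$ for the $L^p$ norm, $|E|$ for the area of $E$, and $\rightharpoonup$ for weak-$*$ convergence in $L^\infty$. The reflection $(x_1,x_2)\mapsto(x_1,-x_2)$ is denoted by $\refl$. We use the coordinates $s=|x|^2/2$ and $\theta=\arg x$, in which $dx=ds\,d\theta$, and regard radial functions as functions of $s$. The flow generated by a stream function $\Psi$ is the flow of $\nabla^\perp\Psi$, that is,
\begin{equation}\label{eq:ham}
\dot s=-\partial_\theta\Psi,\qquad \dot\theta=\partial_s\Psi .
\end{equation}

\paragraph{Outline of this article.} The rest of the introduction states the controllability theorems, and Section~\ref{sec:det} proves them. Section~\ref{sec:random} treats random stirring. The appendix contains the existence of solutions and some facts on rearrangements.

\subsection{Controllability problems}

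\subsubsection{State space}
If $\D$ is the unit disc $\DD$, let $\V=L^\infty(\DD)$. If $\D=\R^2$, let $\V$ consist of the bounded measurable functions with bounded support that are either nonnegative or nonpositive. Their sign need not agree with that of $\gamma$. Two functions $f,g\in\V$ are \emph{rearrangements} of each other if $|\{f\in E\}|=|\{g\in E\}|$ for all Borel sets $E\subset\R\setminus\{0\}$.

\subsubsection{Governing equations}
The Green function is $G(x,y)=\frac1{2\pi}\log|x-y|$ in the plane and $G(x,y)=\frac1{2\pi}\log\frac{|x-y|}{|1-x\bar y|}$ in the disc. We put $K=\nabla_x^\perp G$ and $\G f=\int_\D G(\cdot,y)f(y)\,dy$. Since $G$ is symmetric and invariant under rotations,
\begin{equation}\label{eq:anti}
\int f\,\partial_\theta\G g=-\int g\,\partial_\theta\G f,\qquad\text{and in particular}\qquad\int f\,\partial_\theta\G f=0 .
\end{equation}

\begin{definition}\label{def:sol}
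Let $\omega_\ini\in\V$, and let $z\colon[0,T]\to\D$ be absolutely continuous. A \emph{solution} of \eqref{eq:system} is a jointly measurable family $(X_t)_{t\in[0,T]}$ of invertible measure-preserving transformations of $\D$ with the following property. If $\omega(t)=\omega_\ini\circ X_t^{-1}$, then for almost every $x$ the curve $t\mapsto X_t(x)$ is absolutely continuous, never meets $z(t)$, and satisfies
\[
\dot X_t=u(t,X_t)+\gamma K(X_t,z(t)),\qquad X_0=x .
\]
\end{definition}

Solutions always exist (Lemma~\ref{lem:exist}). Uniqueness for vortex--wave systems is delicate, and the results of \cite{LM,Mey} need assumptions on the vorticity near the vortex. We do not use uniqueness, because our statements hold for every solution.

\subsubsection{Controllability notions}
\begin{definition}
Given $\omega_\ini$, a path $z\colon[0,T]\to\D$ \emph{robustly achieves} a property if there is $\rho>0$ such that the property holds for every solution driven by any absolutely continuous path $\tilde z\colon[0,T]\to\D$ with $\sup|\tilde z-z|\le\rho$.
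\end{definition}

\subsubsection{Main results}
In both theorems, $\gamma$ is an arbitrary nonzero real number.

\begin{theorem}\label{thm:euler}
Let $\D$ be the disc or the plane, let $\omega_\ini,\omega_\fin\in\V$ be rearrangements of each other, and let $\varepsilon>0$. There is $T_0>0$ such that, for all $T\ge T_0$ and $z_\ini,z_\fin\in\D$, some path $z\in C^\infty([0,T];\D)$ from $z_\ini$ to $z_\fin$ robustly achieves
\[
\|\omega(T)-\omega_\fin\|_1<\varepsilon .
\]
\end{theorem}

By interpolation, the same holds in $L^p$ for every $p<\infty$. Conversely, an element of $\V$ that is an $L^1$ limit of reachable states is a rearrangement of $\omega_\ini$. The theorem therefore identifies the closure of the reachable set in $\V$. In the disc, one can also prescribe where the individual fluid particles go.

\begin{theorem}\label{thm:lagrange}
Let $\omega_\ini\in L^\infty(\DD)$, let $\Phi$ be an invertible measure-preserving transformation of $\DD$, and let $\varepsilon>0$. There is $T_0>0$ such that, for all $T\ge T_0$ and $z_\ini,z_\fin\in\DD$, some path $z\in C^\infty([0,T];\DD)$ from $z_\ini$ to $z_\fin$ robustly achieves
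\[
\|X_T-\Phi\|_1<\varepsilon .
\]
\end{theorem}

\begin{remark}
The restriction to large times cannot be removed. By \eqref{eq:ham} and \eqref{eq:anti}, every solution satisfies $\frac{d}{dt}\int s\,\omega=\gamma\,(\partial_\theta\G\omega)(z)$. Hence, in the disc,
\[
\Big|\int_\DD|x|^2\big(\omega(T)-\omega_\ini\big)\,dx\Big|\le C\,|\gamma|\,T\,\|\omega_\ini\|_\infty
\]
with an absolute constant $C$. So the small-time controllability of \cite{DG,MNR} has no analogue for distributed vorticity.
\end{remark}

\begin{remark}
One may also view the control as an additive input in the equation of the vortex alone, as in \cite{MNR}. Along any of our solutions, this input is the difference between $\dot z$ and the regular part of the fluid velocity at $z$. It is continuous in time.
\end{remark}

We do not estimate $T_0$ or the speed of the vortex. The proof uses rotational symmetry, and in the plane it uses the coercivity of the angular impulse. Other domains, and vorticities of both signs in the plane, are not covered.

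\subsection{Examples of controlled flows}

\paragraph{Vortex patches.} Let $\Omega_0,\Omega_1\subset\R^2$ be bounded measurable sets of equal area. One vortex of any strength and either sign deforms the patch $\one_{\Omega_0}$ into $\one_{\Omega_1}$, up to a set of arbitrarily small area. In this sense it can split a patch, merge several patches, or create holes.

\paragraph{Stable vortices and unmixing.} A radial monotone vorticity in the disc is Lyapunov stable \cite{MP85}. An arbitrarily weak vortex nevertheless takes it close to any of its rearrangements. It also restores it approximately from any rearrangement, however finely mixed.

\paragraph{Aref's agitator.} For $\omega_\ini=0$ in the disc, \eqref{eq:system} is the stirring model of \cite{Aref}. Theorem~\ref{thm:lagrange} says that its stirring protocols are dense among all measure-preserving transformations, and that this remains true in the presence of any bounded vorticity.

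\section{Deterministic controllability mechanisms}\label{sec:det}

The symmetry $(\omega,\gamma,z)\mapsto(-\omega\circ\refl,-\gamma,\refl z)$ allows us to assume that $\gamma>0$. We first replace the vortex by a distributed control. Next we solve a linear control problem in an annulus. We use it twice: once to reach a monotone radial state, and once to leave it.

\subsection{The relaxed system}

For $\kappa>0$, a \emph{$\kappa$-control} is a bounded measurable function $m\ge0$ on $[0,T]\times\D$ with bounded support and $\int m(t,x)\,dx\le\kappa$ for almost all $t$. The relaxed system is
\begin{equation}\label{eq:relaxed}
\partial_t\omega+\nabla^\perp\G(\omega+m)\cdot\nabla\omega=0 .
\end{equation}
We use the following classical facts; see \cite{Yud}, \cite[Chapter~2]{MP94}, and \cite{DL}.
\begin{itemize}
\item[(Y1)] For $W\in L^1\cap L^\infty$, the field $\nabla^\perp\G W=\int K(\cdot,y)W(y)\,dy$ is bounded and log-Lipschitz, with constants controlled by $\|W\|_1+\|W\|_\infty$. If $W_n\rightharpoonup W$ with $W_n$ bounded in $L^1\cap L^\infty$, then the fields converge uniformly on bounded sets.
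\item[(Y2)] For $W\in L^\infty(0,T;L^1\cap L^\infty)$, this field has a unique flow $X_t$, which consists of measure-preserving homeomorphisms. The function $g\circ X_t^{-1}$ is the only weak solution in $L^\infty(0,T;L^1\cap L^\infty)$ of the associated transport equation with datum $g$.
\item[(Y3)] For each control $m$ and each datum in $L^1\cap L^\infty$, equation \eqref{eq:relaxed} has a unique solution in that class. This is Yudovich's theorem. Its Lagrangian proof is unaffected by the given log-Lipschitz field $\nabla^\perp\G m$.
\end{itemize}
Two properties of \eqref{eq:relaxed} follow by substitution.
\begin{itemize}
\item[(R)] \emph{Reversal.} If $(\omega,m)$ solves \eqref{eq:relaxed} on $[0,T]$, then so does the pair $(\omega(T-t)\circ\refl,\,m(T-t)\circ\refl)$.
\item[(C)] \emph{Comparison.} Suppose that a $\kappa$-control $m$ generates the flow $X_t$ from the datum $f\in\V$, and let $g\in\V$ satisfy $g\le f$. Then $m+(f-g)\circ X_t^{-1}$ is a $(\kappa+\|f-g\|_1)$-control, and it generates \emph{the same flow} from the datum $g$.
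\end{itemize}

Let $C_0$ denote the continuous functions on $[0,T]\times\D$ that tend to zero at $\partial\D$, or at infinity in the plane. We say that paths $z_n$ \emph{approximate} $m$ if
\[
\gamma\int_0^TF(t,z_n(t))\,dt\to\int_0^T\!\!\int_\D Fm\,dx\,dt\qquad\text{for all }F\in C_0 .
\]

\begin{lemma}\label{lem:stab}
Let $(\omega,X)$ solve \eqref{eq:relaxed} on $[0,T]$ with control $m$ and datum $f\in\V$. Let $f_n\in\V$ be bounded in $L^1\cap L^\infty$, with $f_n\rightharpoonup f$. Let $(\omega^n,X^n)$ be solutions with data $f_n$, either of \eqref{eq:relaxed} with the same control, or of \eqref{eq:system} with paths $z_n$ approximating $m$. Then $\omega^n(T)\rightharpoonup\omega(T)$. If $f_n\to f$ in $L^1$, then $\omega^n(T)\to\omega(T)$ in $L^1$. In the disc, $X^n_T\to X_T$ in $L^2$.
\end{lemma}

\begin{proof}
Let $\mu^n_t$ stand for $m(t)\,dx$ or $\gamma\delta_{z_n(t)}$, respectively. Let $g^n(t)$ be either $\omega^n(t)$ or $g\circ(X^n_t)^{-1}$ for a fixed $g\in L^1\cap L^\infty$. For $\varphi\in C_c^\infty(\R^2)$,
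\begin{equation}\label{eq:weak}
\frac{d}{dt}\int g^n\varphi=\int g^n\,\nabla^\perp\G\omega^n\cdot\nabla\varphi+\int F^n(t,y)\,\mu^n_t(dy),
\end{equation}
where $F^n(t,y)=\int g^n(t,x)K(x,y)\cdot\nabla\varphi(x)\,dx$. Since $|K(x,y)|\le C/|x-y|$, the map $y\mapsto K(\cdot,y)\cdot\nabla\varphi$ is continuous from $\D$ to $L^1(\D)$, and it tends to zero at the boundary or at infinity. Its range is therefore relatively compact, and the right-hand side of \eqref{eq:weak} is bounded.

Along a subsequence, $\omega^n(t)$ and $g^n(t)$ thus converge weakly-$*$, uniformly in $t$, to limits $\bar\omega(t)$ and $\bar g(t)$. The fields $\nabla^\perp\G\omega^n$ converge by (Y1), and $F^n$ converges uniformly to an element of $C_0$. Passing to the limit in the integrated form of \eqref{eq:weak}, we find that $\bar\omega$ and $\bar g$ are weak solutions of the transport equation with field $\nabla^\perp\G(\bar\omega+m)$. By (Y2) and (Y3), $\bar\omega=\omega$, and $g\circ(X^n_T)^{-1}\rightharpoonup g\circ X_T^{-1}$. As the limits are unique, the whole sequences converge.

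If $f_n\to f$ in $L^1$, then $\|\omega^n(T)\|_p\to\|\omega(T)\|_p$ for $p=1,2$. This gives convergence first in $L^2$ and then in $L^1$. In the disc, testing $g\circ(X_T^n)^{-1}$ against the coordinate functions gives $X^n_T\rightharpoonup X_T$. All these maps have the same $L^2$ norm, so the convergence is strong.
\end{proof}

Let $\Reach_\kappa(f)$ be the set of states reached from $f\in\V$ in some finite time by $\kappa$-controls, and let $\cReach_\kappa(f)$ be its $L^1$ closure in $\V$. Concatenation of controls and Lemma~\ref{lem:stab} give
\begin{equation}\label{eq:trans}
g\in\cReach_\kappa(f)\quad\Longrightarrow\quad\cReach_\kappa(g)\subset\cReach_\kappa(f).
\end{equation}
Our main task is to prove the following statement.

\begin{theorem}\label{thm:relaxed}
Let $\omega_\ini,\omega_\fin\in\V$ be rearrangements of each other, and let $\kappa,\varepsilon>0$. There is $T_0$ such that, for every $T\ge T_0$, some $\kappa$-control on $[0,T]$ steers $\omega_\ini$ to a state with $\|\omega(T)-\omega_\fin\|_1<\varepsilon$.
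\end{theorem}

\subsection{Rearranging a passive scalar in a shear flow}

Let $A=\{s_1<s<s_2\}$ with $0\le s_1<s_2<\infty$, and let $H_0\in C^\infty((s_1,s_2))$. A \emph{perturbation} is a function $h(t,x)$ on $[0,T]\times A$ that is smooth on each of finitely many closed time intervals partitioning $[0,T]$, is supported in a compact subset of $A$, and satisfies $|\Delta h|\le1$. Let $\mathcal F$ be the set of time-$T$ maps generated by $H_0+h$, for all $T$ and all perturbations $h$. It is a semigroup, and it is invariant under $X\mapsto\refl X^{-1}\refl$.

We will use the composition rule for Hamiltonian flows: if $H$ generates $X_t$ and $g_t$ generates $\Phi_t$, then $H+g_t\circ X_t^{-1}$ generates $X_t\circ\Phi_t$.

\begin{proposition}\label{prop:linear}
If $f,g\in L^\infty(A)$ are rearrangements of each other, then
\[
\inf_{X\in\mathcal F}\|f\circ X^{-1}-g\|_1=0 .
\]
\end{proposition}

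\begin{proof}
Let $f^\downarrow$ be the radial nonincreasing rearrangement of $f$ on $A$. It suffices to treat $g=f^\downarrow$. Indeed, applying this case to $g\circ\refl$ and using the invariance of $\mathcal F$ yields maps in $\mathcal F$ that take $g^\downarrow=f^\downarrow$ close to $g$. We can then compose, because all maps act isometrically on $L^1$.

Assume $M=\|f\|_\infty>0$. Choose $X_n\in\mathcal F$ such that $f_n=f\circ X_n^{-1}$ satisfies
\[
\int f_n\,s\to J_*:=\inf_{X\in\mathcal F}\int (f\circ X^{-1})\,s .
\]
Along a subsequence, $f_n\rightharpoonup\bar f$ and $f_n^2\rightharpoonup\bar f^2+\sigma$ with $\sigma\ge0$. Since $\mathcal F$ is a semigroup,
\begin{equation}\label{eq:min}
\int f_n\,(s\circ X)\ge J_*=\int\bar f\,s\qquad(X\in\mathcal F,\ n\in\mathbb N).
\end{equation}
We show that $\bar f$ is radial and nonincreasing and that $\sigma=0$. Then $f_n\to\bar f$ in $L^2$, so $\bar f$ is a rearrangement of $f$, and $\bar f=f^\downarrow$.

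\step{Step 1. First and second variations.} Let $\mathsf R_t$ be the flow of $H_0$, and let $\Phi_t$ be the flow of some $q\in C_c^\infty(A)$. The isotopy $\mathsf R_t\circ\Phi_{\lambda t}$, $0\le t\le1$, is generated by $H_0+\lambda q\circ\mathsf R_t^{-1}$. Hence $\mathsf R_1\circ\Phi_\lambda\in\mathcal F$ for small $|\lambda|$. Since $\mathsf R_1$ preserves $s$, \eqref{eq:min} shows that $\lambda\mapsto\int\bar f\,(s\circ\Phi_\lambda)$ has a local minimum at $0$.

The first derivative gives $\int\bar f\,\partial_\theta q=0$ for all $q$, so $\bar f$ is radial. Now take $q=k(s)\cos\theta$ with $k\in C_c^\infty((s_1,s_2))$. By \eqref{eq:ham}, $\dot s=k\sin\theta$ and $\dot\theta=k'\cos\theta$, whence $\ddot s=kk'$. The second derivative therefore gives $\int\bar f\,(k^2)'\,ds\ge0$. Every nonnegative test function is a $C^1$ limit of such squares $k^2$, so $\bar f$ is nonincreasing.

\step{Step 2. A chain of islands.} Suppose that $\sigma\ne0$. Choose $s_0\in(s_1,s_2)$ that is a continuity point of $\bar f$ and a Lebesgue point of $\bar\sigma(s)=\int_0^{2\pi}\sigma\,d\theta$, with $\bar\sigma(s_0)>0$. Put $\Omega=H_0'(s_0)$ and $b=H_0''(s_0)$. Take $\mu\ne0$ with $\mu b\ge0$, and fix $\xi\in C_c^\infty((-2,2)^2)$ equal to $1$ on $[-1,1]^2$. For a large integer $N$ and a phase $\vartheta$, set $\ell=1/N$ and $\theta_j=\vartheta+2\pi j\ell$, and define
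\begin{gather*}
h_\ell=\sum_{j=1}^N\xi\Big(\frac{s-s_0}\ell,\frac{\theta-\theta_j}\ell\Big)\Big[\frac\mu2(s-s_0)^2+\frac\mu2(\theta-\theta_j)^2-E(s)\Big],\\
E(s)=H_0(s)-H_0(s_0)-\Omega(s-s_0)-\frac b2(s-s_0)^2 .
\end{gather*}
The summands have disjoint supports, and $E$ vanishes to third order at $s_0$. Thus $\|h_\ell\|_{C^2}\le C(|\mu|+\ell)$. We fix $\mu$ so small that $|\Delta h_\ell|\le1/2$ for all large $N$.

Let $Y_t$ be the flow of the autonomous Hamiltonian $H_0-\Omega s+h_\ell$. It preserves the strip $\Sigma=\{|s-s_0|<2\ell\}$, and it preserves $s$ outside $\Sigma$. On the box $\{|s-s_0|\le\ell,\ |\theta-\theta_j|\le\ell\}$, this Hamiltonian equals a constant plus the definite quadratic form
\[
\frac{b+\mu}2(s-s_0)^2+\frac\mu2(\theta-\theta_j)^2 .
\]
So each box contains an invariant ellipse on which $Y_t$ is linear and periodic, with period $\tau=2\pi/\sqrt{\mu(b+\mu)}$. This ellipse contains the square
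\[
Q_j=\{|s-s_0|<c\ell,\ |\theta-\theta_j|<c\ell\},
\]
where $c\in(0,1)$ depends only on $b$ and $\mu$. Write $Q=\bigcup_jQ_j$. By averaging over $\vartheta$, we can choose the phase so that, for large $N$,
\begin{equation}\label{eq:phase}
\int_Q\sigma\ge\frac c\pi\int_{s_0-c\ell}^{s_0+c\ell}\bar\sigma\,ds\ge\frac{c^2}{\pi}\,\bar\sigma(s_0)\,\ell .
\end{equation}

\step{Step 3. Slow motion inside the islands.} Let $\Phi_t$, $0\le t\le1$, be generated by a smooth function $q_t$ with compact support in $Q$. Let $\mathrm{Rot}_\alpha$ be the rotation by the angle $\alpha$. On $[0,T]$, the isotopy $\mathrm{Rot}_{\Omega t}\circ Y_t\circ\Phi_{t/T}$ is generated by
\[
H_0+\big(h_\ell+T^{-1}q_{t/T}\circ Y_t^{-1}\big)\circ\mathrm{Rot}_{\Omega t}^{-1}.
\]
Because $Y_t$ is linear and periodic on the ellipses, the term involving $q$ is $O(1/T)$ in $C^2$. Hence $\mathrm{Rot}_{\Omega k\tau}\circ Y_{k\tau}\circ\Phi_1\in\mathcal F$ for all large integers $k$, and \eqref{eq:min} gives
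\[
J_*\le\int f_n\,(s\circ Y_{k\tau}\circ\Phi_1).
\]
By the mean ergodic theorem, the Ces\`aro means of $s\circ Y_{k\tau}$ converge in $L^2$ to a function $\hat s$. It depends neither on $n$ nor on $\Phi$, and it satisfies
\[
\hat s=s\ \text{ on }Q\cup(A\setminus\Sigma),\qquad|\hat s-s|\le4\ell,\qquad\int(\hat s-s)=0 .
\]
Since $\Phi_1$ is supported in $Q$, averaging over $k$ yields
\[
J_*\le\int f_n(\hat s-s)+\int(f_n\circ\Phi_1^{-1})\,s .
\]
Let $f_n^j$ be the rearrangement of $f_n|_{Q_j}$ that is a nonincreasing function of $s$ on $Q_j$. By Lemma~\ref{lem:square}, we can make $f_n\circ\Phi_1^{-1}$ arbitrarily close to $f_n^j$ on each $Q_j$. Therefore
\begin{equation}\label{eq:balance}
J_*-\int f_n\,s\le\int f_n(\hat s-s)-\int_Qf_n\,(s-s_0)+\sum_j\int_{Q_j}f_n^j\,(s-s_0).
\end{equation}

\step{Step 4. The gain exceeds the loss.} Let $a_n^j\in[-M,M]$ be a median of $f_n$ on $Q_j$. Then $f_n^j-a_n^j$ and $s-s_0$ have opposite signs. On each half of $Q_j$, the function $|f_n^j-a_n^j|$ is nondecreasing in $|s-s_0|$. Chebyshev's integral inequality gives
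\[
\int_{Q_j}f_n^j\,(s-s_0)\le-\frac{c\ell}2\int_{Q_j}|f_n-a_n^j|\le-\frac{c\ell}{4M}\int_{Q_j}(f_n-a_n^j)^2 .
\]
The lower limit of the last integral as $n\to\infty$ is at least $\int_{Q_j}\sigma$. We let $n\to\infty$ in \eqref{eq:balance}, and use that $\hat s-s$ and $(s-s_0)\one_Q$ have zero mean. This gives
\[
\frac{c\ell}{4M}\int_Q\sigma\le5\ell\int_\Sigma|\bar f-\bar f(s_0)| .
\]
As $N\to\infty$, the right-hand side is $o(\ell^2)$ by the continuity of $\bar f$ at $s_0$. By \eqref{eq:phase}, the left-hand side is at least a positive constant times $\ell^2$. This contradiction shows that $\sigma=0$.
\end{proof}

\subsection{Reaching the ordered state}

Set $\varsigma=-1$ when we work with nonpositive vorticities in the plane, and $\varsigma=1$ in all other cases. Let $s_{\max}=1/2$ in the disc and $s_{\max}=\infty$ in the plane. A radial function $f$ is \emph{ordered} if $\varsigma f$ is nonincreasing in $s$. Each $f\in\V$ has a unique ordered rearrangement $f^*$. For an annulus $A$, let $\Ord_Af$ be equal to $f$ outside $A$ and to the ordered rearrangement of $f|_A$ in $A$. The functional
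\[
I(f)=\varsigma\int_\D s\,f\,dx
\]
is bounded below on each class of rearrangements. By \eqref{eq:anti}, it is conserved by \eqref{eq:relaxed} when $m=0$.

\begin{proposition}\label{prop:descent}
Let $\omega_0\in\V$ and $\kappa>0$, and put $I_*=\inf\{I(f):f\in\Reach_\kappa(\omega_0)\}$. Every sequence $\omega_n\in\Reach_\kappa(\omega_0)$ with $I(\omega_n)\to I_*$ converges to $\omega_0^*$ in $L^1$.
\end{proposition}

\begin{proof}
Write $\Reach=\Reach_\kappa(\omega_0)$ and $M=\|\omega_0\|_\infty$. After passing to a subsequence, we may assume $\omega_n\rightharpoonup\bar\omega$. In the plane, the sequence is tight because $\int s|\omega_n|=I(\omega_n)$ is bounded.

\step{Step 1. Weak limits are radial.} Take $m\in C_c^\infty(\D)$ with $m\ge0$ and $\int m\le\kappa$, and use it as a constant control starting from $\omega_n$. By \eqref{eq:ham} and \eqref{eq:anti},
\[
\frac d{dt}I(\omega(t))=-\varsigma\int\omega(t)\,\partial_\theta\G m .
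\]
The function $\partial_\theta\G m=\G\partial_\theta m$ has bounded gradient, and in the plane it vanishes at infinity. Velocities are bounded by (Y1), so the second derivative of $I(\omega(t))$ is bounded uniformly in $n$. Hence
\[
I_*\le I(\omega_n)-t\varsigma\int\omega_n\,\partial_\theta\G m+Ct^2 .
\]
Letting $n\to\infty$ and then $t\to0$, and using \eqref{eq:anti}, we obtain $\varsigma\int m\,\partial_\theta\G\bar\omega\ge0$. As $m$ is arbitrary, $\varsigma\,\partial_\theta\G\bar\omega\ge0$. This function has zero mean on each circle centered at the origin, so it vanishes. Thus $\bar\omega$ is radial. The same holds for the weak limit of any minimizing sequence.

\step{Step 2. Choice of an annulus.} Fix $s_0\in(0,s_{\max})$ and set $\beta=4M+2$. Choose $d>0$ so small that $A'=\{|s-s_0|<2d\}$ has compact closure in $\D\setminus\{0\}$ and $2\beta|A'|\le\kappa$. Let $\chi(s)\in[0,1]$ be smooth, with $\chi=0$ for $|s-s_0|\le d$ and $\chi=1$ outside $A'$. Denote by $\Av$ the average over $\theta$, put $\Av^\perp=\mathrm{id}-\Av$, and define
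\[
\phi[f]=\G\Av^\perp(\chi f),\qquad r[f]=2\nabla\chi\cdot\nabla\phi[f]+\phi[f]\,\Delta\chi .
\]
The function $r[f]$ vanishes outside $A'$, and $\phi[f]$ has zero mean on circles. By (Y1), the map $f\mapsto r[f]$ turns weak-$*$ convergence of sequences bounded in $L^1\cap L^\infty$ into uniform convergence. Moreover, $r[f]=0$ for radial $f$. Step~1 therefore provides $\eta>0$ such that
\begin{equation}\label{eq:small}
f\in\Reach,\quad I(f)\le I_*+2\eta\qquad\Longrightarrow\qquad\|r[f]\|_\infty\le\tfrac12 .
\end{equation}
Now choose $a\in(0,d)$ with $8\pi Ma^2\le\eta$, and set $A=\{|s-s_0|<a\}$.

\step{Step 3. A feedback that isolates $A$.} Fix $n$ with $I(\omega_n)\le I_*+\eta$, and let $h$ be any perturbation in $A$, on any time interval $[0,T]$. Define
\begin{equation}\label{eq:feedback}
\Psi_t[f]=\G\big(\one_{\D\setminus A}\Av f+\beta\one_{A'}\big)+\chi\,\phi[f]+h(t).
\end{equation}
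The functions $(1-\chi)\phi[f]$ and $h(t)$ have compact support in $\D$. Hence $\Psi_t[f]=\G W_t[f]$, where
\begin{equation}\label{eq:W}
W_t[f]=\one_{\D\setminus A}\Av f+\beta\one_{A'}+\chi^2\Av^\perp f+r[f]+\Delta h(t).
\end{equation}

We claim that there is $\omega(t)=\omega_n\circ X_t^{-1}$ on $[0,T]$ such that $X_t$ is generated by $\Psi_t[\omega(t)]$. To see this, consider the functions $f(t,x)$ with $|f|\le M$ and $\|f(t)\|_1\le\|\omega_0\|_1$. In the plane, require also that they be supported in a ball $B_R$. They form a convex weakly compact subset of $L^2$. The fields $\nabla^\perp\Psi_t[f(t)]$ are bounded and log-Lipschitz in $x$, uniformly in $f$ and $R$. So, for large $R$, transporting $\omega_n$ by their flows maps this set into itself. Weak convergence of $f$ implies weak convergence of the fields. By the Arzel\`a--Ascoli theorem and uniqueness of trajectories, it then implies locally uniform convergence of the flows. The map is thus weakly continuous, and the Schauder--Tychonoff theorem proves the claim.

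Near $\partial A$ the stream function is radial. Therefore $A$ and the two components of its complement are invariant. In particular, $\int_{\{s<s_0-a\}}\omega(t)$ is constant. The radial derivative of the first term in \eqref{eq:feedback} is determined by the enclosed circulation, so on $A$ it does not depend on time. Since $\chi=0$ on $A$, the flow in $A$ is generated by $H_0+h$, where $H_0$ is smooth and radial and depends on $\omega_n$ but not on $h$.

Outside $A$, only $\chi\phi$ contributes to $\partial_\theta\Psi$. By \eqref{eq:anti},
\begin{equation}\label{eq:conserve}
\frac d{dt}\int_{\D\setminus A}s\,\omega=-\int\chi\omega\,\partial_\theta\G(\chi\omega)=0 .
\end{equation}
A rearrangement inside $A$ changes $I$ by at most $2Ma|A|=8\pi Ma^2\le\eta$. Consequently,
\begin{equation}\label{eq:stay}
I(\omega(t))\le I_*+2\eta\qquad(0\le t\le T).
\end{equation}

\step{Step 4. The feedback is a $\kappa$-control.} The function $\omega$ solves \eqref{eq:relaxed} with $m(t)=W_t[\omega(t)]-\omega(t)$. By \eqref{eq:W}, $m=0$ outside $A'$. In $A'$,
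\[
|m-\beta|\le4M+\|r[\omega(t)]\|_\infty+1 .
\]
As long as $\|r[\omega(t)]\|_\infty\le1$, we therefore have $0\le m\le2\beta\one_{A'}$. Up to such a time, $m$ is a $\kappa$-control and $\omega(t)\in\Reach$. Then \eqref{eq:small} and \eqref{eq:stay} improve the bound to $\|r[\omega(t)]\|_\infty\le1/2$. This norm is continuous in $t$ and initially at most $1/2$, so the bound holds on all of $[0,T]$. Thus $\omega(T)\in\Reach$, regardless of the size of $T$.

\step{Step 5. Conclusion.} By Proposition~\ref{prop:linear}, we can choose $h$ so that $\omega(T)$ is arbitrarily close to $\Ord_A\omega_n$ on $A$. Together with \eqref{eq:conserve}, this gives $I_*\le I(\Ord_A\omega_n)$. Hence $I(\omega_n)-I(\Ord_A\omega_n)\to0$, and Lemma~\ref{lem:bathtub} yields $\|\omega_n-\Ord_A\omega_n\|_1\to0$.

Bounded monotone functions of $s$ form a compact subset of $L^1(A)$. It follows that $\omega_n\to\bar\omega$ in $L^1(A)$ and that $\bar\omega$ is ordered on $A$. Since $s_0$ was arbitrary, $\bar\omega$ is ordered on $\D$. By boundedness and tightness, the convergence holds in $L^1(\D)$. So $\bar\omega$ is a rearrangement of $\omega_0$, and $\bar\omega=\omega_0^*$.
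\end{proof}

\subsection{Leaving the ordered state}

Reversing Proposition~\ref{prop:descent} shows that a target is reached from \emph{some} state near its ordered rearrangement. This is not enough, because that state may have to be prepared with a much higher precision. The next lemma prepares, with any precision, the states that lie slightly \emph{below} an ordered one.

\begin{lemma}\label{lem:below}
Let $S\in\V$ be ordered. Let $f\in\V$ satisfy $f\le S$ and $\|S-f\|_1\le\kappa/2$, and in the plane assume $\varsigma f\ge0$ and $\varsigma S\ge0$. Then $f\in\cReach_\kappa(f^*)$.
\end{lemma}

\begin{proof}
Put $\beta=\|S\|_\infty+1$. Take a disc centered at the origin that contains the supports of $f$ and $S$; if $\D=\DD$, take $\DD$ itself. Divide it into $n\ge2$ concentric rings of equal area, the first ring being a disc. Let $A_k$ be the open annulus formed by the $k$-th and $(k+1)$-th rings. Choose $n$ so large that $2\beta|A_k|\le\kappa/2$.

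Let $\mathcal C$ be the set of rearrangements $g\in\V$ of $f$ with $g\le S$. A \emph{twist} is a map $\mathsf R(s,\theta)=(s,\theta+\alpha(s))$ with measurable $\alpha$. The set $\mathcal C$ is invariant under twists. It is also invariant under each $\Ord_{A_k}$, because rearranging preserves inequalities and $S$ is ordered. Call $g\in\mathcal C$ \emph{good} if $g\circ\mathsf R\in\cReach_\kappa(f^*)$ for all twists $\mathsf R$. Clearly $f^*$ is good.

\step{Step 1. Undoing one sorting operation.} Let $A=A_k$ and $g\in\mathcal C$. We show that $g$ is good if $\Ord_Ag$ is good. Since $\Ord_A(g\circ\mathsf R)=(\Ord_Ag)\circ\mathsf R$, it suffices to prove that $g\in\cReach_\kappa(f^*)$. For a perturbation $h$ in $A$, let $X_t$ be generated by $\G W$, where
\[
W(t)=S\,\one_{\D\setminus A}+\beta\one_A+\Delta h(t).
\]
We have $\G\Delta h=h$. Thus $X_t$ is a twist $\mathsf R_t$ outside $A$, and in $A$ it is generated by $H_0+h$ with a fixed smooth radial $H_0$. For any $g'\in\mathcal C$, the function $m=W-g'\circ X_t^{-1}$ is nonnegative, and
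\[
\int m=\int(S-f)+\int_A(\beta-S)\le\kappa .
\]
So $m$ is a $\kappa$-control, and it generates $X_t$ from $g'$.

By Proposition~\ref{prop:linear}, choose $T$ and $h$ so that $X_T$ takes $(\Ord_Ag)|_A$ as close to $g|_A$ as we like. Extend $\mathsf R_T$ to $A$ by the identity, and start from $g'=(\Ord_Ag)\circ\mathsf R_T$. This state belongs to $\cReach_\kappa(f^*)$ by assumption. The final state equals $g$ outside $A$ and is close to $g$ in $A$. By \eqref{eq:trans}, $g\in\cReach_\kappa(f^*)$.

\step{Step 2. Finitely many operations sort $f$.} This is a block version of bubble sort. The operations $\Ord_{A_k}$ commute with passing to the superlevel sets of $\varsigma f$. Suppose that such a set fills the fractions $p_1,\dots,p_n\in[0,1]$ of the rings. Apply $\Ord_{A_1},\dots,\Ord_{A_{n-1}}$ in this order. By induction on $k$, after the $k$-th operation the set fills the innermost fraction $(p_1+\dots+p_{k+1}-k)^+$ of the $(k+1)$-th ring. Hence, after this pass, the function agrees with $f^*$ on the last ring. We repeat the procedure on the first $n-1$ rings, and so on, down to the first two rings. In finitely many operations, $f$ becomes $f^*$. By Step~1 and backward induction, $f$ is good.
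\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:relaxed}]
Write $\omega^*=\omega_\ini^*=\omega_\fin^*$ and $\kappa'=\kappa/3$. We first show that $\omega_\fin\in\cReach_\kappa(\omega^*)$.

\step{Step 1. A slightly larger target.} Extend $\omega^*$ to $s\le0$ by the constant $\omega^*(0^+)$. For $\delta>0$, define
\[
S(s)=\delta\,\big\lceil\omega^*(s-\varsigma\delta)/\delta\big\rceil\qquad(0<s<s_{\max}).
\]
Then $S\in\V$ is ordered, takes its values in $\delta\mathbb Z$, and satisfies $S\ge\omega^*$. In the plane, $\varsigma S\ge0$. Moreover, $e:=\|S-\omega^*\|_1\to0$ as $\delta\to0$. Take $\delta$ so small that $e\le\kappa'$.

Let $B_R\subset\D$ be a disc centered at the origin that contains the supports of $\omega_\fin$ and $S$. Ryff's theorem \cite{Ryff} provides a function $\mathfrak s$ on $B_R$, with the same distribution as $s$, such that $\omega_\fin=\omega^*(\mathfrak s)$. Put $\tilde\omega=S(\mathfrak s)$, extended by zero. This is a rearrangement of $S$, and $\|\tilde\omega-\omega_\fin\|_1=e$.

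Fix $0<\eta<\min\{2\pi\delta^2,\kappa'/2\}$. We apply Proposition~\ref{prop:descent} to $\tilde\omega\circ\refl$ and then use (R). This gives a rearrangement $g\in\V$ of $S$ with
\[
\tilde\omega\in\Reach_{\kappa'}(g),\qquad\|g-S\|_1\le\eta .
\]
Set $f=\min\{g,S\}$. Then $\|S-f\|_1\le\eta$ and $\|g-f\|_1\le\eta$. Also $f^*\le S$, so $\|S-f^*\|_1=\int(S-f)\le\eta$.

\step{Step 2. We have $\omega^*\le f^*$.} Note that $f$ takes its values in $\delta\mathbb Z$ and that $f\ge\inf S$. Suppose that $f^*(s')<\omega^*(s')$ for some $s'\in(0,s_{\max})$. Let $J$ be the open interval with endpoints $s'$ and $s'+\varsigma\delta$.

If $J\subset(0,s_{\max})$, then monotonicity gives, for $s\in J$,
\[
f^*(s)\le f^*(s')<\omega^*(s')\le\omega^*(s-\varsigma\delta)\le S(s).
\]
Thus $S-f^*\ge\delta$ on $J$, and $\|S-f^*\|_1\ge2\pi\delta^2>\eta$. This contradicts Step~1.

If $J\not\subset(0,s_{\max})$, then $\omega^*(s-\varsigma\delta)\ge\omega^*(s')$ for all $s\in(0,s_{\max})$. Hence $f^*\ge\inf S\ge\omega^*(s')$, again a contradiction.

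\step{Step 3. Two comparisons.} Since $f\le g$, property (C) shows that $\Reach_{2\kappa'}(f)$ contains a state within $\eta$ of $\tilde\omega$. By Lemma~\ref{lem:below} and \eqref{eq:trans}, $\Reach_{2\kappa'}(f^*)$ contains a state within $2\eta$ of $\tilde\omega$. Since $\omega^*\le f^*\le S$, a second use of (C) shows that $\Reach_\kappa(\omega^*)$ contains a state within $2\eta+e$ of $\tilde\omega$. This state is within $2\eta+2e$ of $\omega_\fin$. As $e$ and $\eta$ can be arbitrarily small, $\omega_\fin\in\cReach_\kappa(\omega^*)$.

\step{Step 4. All large times.} Fix a $\kappa$-control $m_1$ that steers $\omega^*$ to within $\varepsilon/2$ of $\omega_\fin$. By Lemma~\ref{lem:stab}, there is an $L^1$ neighborhood $U$ of $\omega^*$ such that $m_1$ steers every rearrangement of $\omega^*$ in $U$ to within $\varepsilon$ of $\omega_\fin$. By Proposition~\ref{prop:descent}, all states of $\Reach_\kappa(\omega_\ini)$ at which $I$ is close enough to its infimum belong to $U$. We steer $\omega_\ini$ to such a state and switch the control off for an arbitrary time. This does not change $I$, so the state stays in $U$. Finally we apply $m_1$.
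\end{proof}

\subsection{Eulerian and Lagrangian controllability}

It remains to return to the point vortex. We use the classical chattering construction; compare \cite[Section~3]{DG}.

\begin{lemma}\label{lem:chatter}
Every $\gamma$-control $m$ on $[0,T]$ is approximated by smooth paths $z_n$ in $\D$. Their values at finitely many fixed times can be prescribed in $\D$. Any paths $\tilde z_n$ in $\D$ with $\sup|\tilde z_n-z_n|\to0$ also approximate $m$.
\end{lemma}

\begin{proof}
Divide $[0,T]$ into intervals $J$ of length at most $1/n$. Cover the spatial support of $m$ in $\D$ by finitely many disjoint Borel sets $E\subset\D$ of diameter at most $1/n$, and pick $y_E\in E$. During $J$, let the vortex stay at each $y_E$ for the time $\gamma^{-1}\int_J\int_Em$. These times add up to at most the length of $J$. For the remaining time, place the vortex at a point $y_n$, where $y_n$ tends to $\partial\D$ or to infinity. Modify this path on a set of times of measure at most $1/n$ so that it becomes smooth and takes the prescribed values. All the assertions follow from the uniform continuity of functions in $C_0$ and from their decay.
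\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:euler}]
Take $T_0$ and $m$ from Theorem~\ref{thm:relaxed} with $\kappa=\gamma$. Take $z_n$ from Lemma~\ref{lem:chatter}, with the required endpoints. If no $z_n$ robustly achieved the estimate, there would be paths $\tilde z_n$ within $1/n$ of $z_n$ and corresponding solutions with $\|\omega^n(T)-\omega_\fin\|_1\ge\varepsilon$. This contradicts Lemma~\ref{lem:stab}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lagrange}]
The idea is to use the vorticity itself to label the particles. Let $\iota\colon\DD\to[0,1)$ be an injective Borel function, and put $\delta=\gamma/(4\pi)$. Choose a bounded Borel representative of $\omega_\ini\circ\Phi^{-1}$, and define
\[
w=\delta\big\lceil(\omega_\ini\circ\Phi^{-1})/\delta\big\rceil+\delta\iota .
\]
Then $w$ is injective, and $\omega_\ini\le w\circ\Phi\le\omega_\ini+2\delta$. By the Lusin--Souslin theorem, there is a bounded Borel map $F$ with $F(w(y))=y$ on $\DD$. Approximating $F$ in $L^1$ of the law of $w$, we find a Lipschitz map $\tilde F$ with $\|\tilde F\circ w-\mathrm{id}\|_1<\varepsilon/4$. For any invertible measure-preserving map $X$, it follows that
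\[
\|X-\Phi\|_1\le\frac\varepsilon2+\operatorname{Lip}(\tilde F)\,\|w\circ X-w\circ\Phi\|_1
=\frac\varepsilon2+\operatorname{Lip}(\tilde F)\,\|w-(w\circ\Phi)\circ X^{-1}\|_1 .
\]
Apply Theorem~\ref{thm:relaxed} with $\kappa=\gamma/2$, initial state $w\circ\Phi$, and target $w$. For every large $T$, we obtain a flow with $\|X_T-\Phi\|_1<\varepsilon$. Since $\|w\circ\Phi-\omega_\ini\|_1\le\gamma/2$, property (C) shows that a $\gamma$-control generates the same flow from $\omega_\ini$. We conclude as in the previous proof, using the last assertion of Lemma~\ref{lem:stab}.
\end{proof}

\section{Homogenization under random stirring}\label{sec:random}

Let $\D=\DD$ and fix $z_\ini\in\DD$. Let $Z_1,Z_2,\dots$ be independent, identically distributed, absolutely continuous random loops $[0,1]\to\DD$ based at $z_\ini$. We make the following assumption.
\begin{description}
\item[(S) Support.] \emph{Every uniform neighborhood of every smooth loop in $\DD$ based at $z_\ini$ contains $Z_1$ with positive probability.}
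\end{description}
The vortex follows the path $z(t)=Z_k(t-k+1)$ for $t\in[k-1,k]$. A random solution is \emph{non-anticipating} if there is a filtration $(\mathcal F_k)$ such that $\omega(k)$ and $Z_k$ are $\mathcal F_k$-measurable and $Z_{k+1}$ is independent of $\mathcal F_k$. Such solutions are obtained by choosing the subsequence in Lemma~\ref{lem:exist} measurably on each unit time interval.

\begin{theorem}\label{thm:random}
Assume \textup{(S)}. Let $\gamma\ne0$, and let $\omega_\ini\in L^\infty(\DD)$ have mean value $c$. Every non-anticipating solution has the following properties.
\begin{enumerate}
\item[(i)] For each rearrangement $\omega_\fin$ of $\omega_\ini$ and each $\varepsilon>0$, one has $\mathbb P(\|\omega(k)-\omega_\fin\|_1<\varepsilon)>0$ for all large integers $k$.
\item[(ii)] Almost surely, $\liminf_{k\to\infty}\|\omega(k)-c\|_{H^{-1}}=0$.
\end{enumerate}
If $\omega_\ini$ is not constant, then almost surely the orbit is not relatively compact in $L^2$, and it is unbounded in $H^r$ for every $r>0$.
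\end{theorem}

\begin{proof}
By Lemma~\ref{lem:chatter}, the path in Theorem~\ref{thm:euler} can be chosen to visit $z_\ini$ at all integer times. Then (i) follows from (S) and independence.

For (ii), let $\mathcal K$ be the set of functions with mean value $c$ and $\|f\|_\infty\le\|\omega_\ini\|_\infty$. It is compact in $H^{-1}$, and on it the $H^{-1}$ topology is the weak-$*$ topology. Fix $\varepsilon>0$ and $f\in\mathcal K$. The rearrangements $s\mapsto f^*(ns\bmod\frac12)$ of $f$ converge weakly-$*$ to $c$. By Theorem~\ref{thm:relaxed}, some $\gamma$-control therefore steers $f$, in an integer time $T_f$, to within $\varepsilon/2$ of $c$ in $H^{-1}$.

We argue by contradiction with Lemmas~\ref{lem:stab} and~\ref{lem:chatter}, as in the proof of Theorem~\ref{thm:euler}. This gives a neighborhood $U_f$ of $f$ in $\mathcal K$, a smooth path $z_f$ visiting $z_\ini$ at integer times, and $\rho_f>0$ with the following property. Every solution that starts in $U_f$ and is driven by a path within $\rho_f$ of $z_f$ satisfies $\|\omega(T_f)-c\|_{H^{-1}}<\varepsilon$.

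Finitely many sets $U_f$ cover $\mathcal K$. Hence (S) provides $T\in\mathbb N$ and $p>0$ such that, for all $n$,
\[
\mathbb P\big(\|\omega(k)-c\|_{H^{-1}}<\varepsilon\text{ for some integer }k\in(n,n+T]\ \big|\ \mathcal F_n\big)\ge p .
\]
By the conditional Borel--Cantelli lemma, almost surely the inequality holds for infinitely many $k$. This proves (ii). The last assertion follows because $\|\omega(k)-c\|_2$ does not depend on $k$ and $H^r$ embeds compactly in $L^2$.
\end{proof}

\appendix
\section{Appendix}

\subsection{Existence of solutions}
The following argument is that of \cite{MP91}; see also \cite{CLMN}. We include it because the path is prescribed here.

\begin{lemma}\label{lem:exist}
For each $\omega_\ini\in\V$ and each absolutely continuous path $z\colon[0,T]\to\D$, there is a solution in the sense of Definition~\ref{def:sol}.
\end{lemma}

\begin{proof}
Assume $\gamma>0$. For small $\delta$, let $(\omega^\delta,X^\delta)$ solve \eqref{eq:relaxed} with $m=\gamma(\pi\delta^2)^{-1}\one_{B(z(t),\delta)}$. By the mean value property, $\nabla^\perp\G m=\gamma K(\cdot,z(t))$ outside this ball. Everywhere, $\nabla^\perp\G m$ is the sum of a field tangent to the circles around $z(t)$ and a uniformly bounded field. Therefore
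\[
\Big|\frac d{dt}\big|X^\delta_t-z(t)\big|\Big|\le C+|\dot z(t)| .
\]
Let $\Lambda_\delta=\sup_t\log^+\big(1/|X_t^\delta-z(t)|\big)$. Since $X_t^\delta$ preserves measure,
\[
\int\Lambda_\delta\,dx\le\int\log^+\frac1{|x-z(0)|}\,dx+\int_0^T(C+|\dot z|)\,dt\int_{|y|<1}\frac{dy}{|y|}.
\]
As in Lemma~\ref{lem:stab}, along a subsequence $\omega^\delta(t)\rightharpoonup\omega(t)$ uniformly in $t$, and $\nabla^\perp\G\omega^\delta\to u$ uniformly on bounded sets.

By Fatou's lemma, for almost every $x$ a further subsequence of the trajectories $X^\delta_t(x)$ stays at a positive distance from the vortex. A limit of these trajectories solves the equation in Definition~\ref{def:sol} and avoids the vortex. Near this curve the fields converge uniformly, and their limit is log-Lipschitz. So the curve is unique, and the original subsequence converges to it. The same argument applies to backward trajectories from any time $t$. Displacements are uniformly bounded. Thus the limit maps $X_t$ are measure-preserving and invertible, and $\omega(t)=\omega_\ini\circ X_t^{-1}$.
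\end{proof}

\subsection{Rearrangements}
The first lemma is a form of a classical approximation theorem; see \cite{BG} and the references there.

\begin{lemma}\label{lem:square}
Let $f,g\in L^\infty(Q)$ be rearrangements of each other on an open square $Q$, and let $\varepsilon>0$. Some smooth time-dependent stream function with compact support in $Q$ has a time-one map $\Phi$ with $\|f\circ\Phi^{-1}-g\|_1<\varepsilon$.
\end{lemma}

\begin{proof}
Replace $f$ and $g$ by their averages on a fine square grid. Monotone rearrangement is a contraction in $L^1$, so some permutation of the cells takes the first step function close to the second. This permutation is a product of transpositions of adjacent cells. On step functions, such a transposition acts like the half-turn of the rectangle formed by the two cells. It therefore suffices to approximate in measure the half-turn of a rectangle $(-a,a)\times(-b,b)$.

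For a large even integer $p$, let $q=((x_1/a)^p+(x_2/b)^p)^{2/p}$. This function is even and homogeneous of degree two. Its orbits thus have a common period, and the half-period map is $-\mathrm{id}$. Use the stream function $F(q)$, where $F$ is smooth, constant near $0$, zero on $[1-\delta,\infty)$, and satisfies $F'=1$ on $[\delta,1-2\delta]$. After that half-period, its flow equals $-\mathrm{id}$ on all but an arbitrarily small part of the rectangle, if $p$ is large and $\delta$ is small.
\end{proof}

The second lemma is the estimate behind the stability results of \cite{WP,MP85}.

\begin{lemma}\label{lem:bathtub}
For a bounded annulus $A=\{s_1<s<s_2\}$ and $f\in\V$ with $\|f\|_\infty\le M$,
\[
\|f-\Ord_Af\|_1^2\le16\pi M\,\big(I(f)-I(\Ord_Af)\big).
\]
\end{lemma}

\begin{proof}
For $|\lambda|<M$, let $E_\lambda=A\cap\{\varsigma f>\lambda\}$, and let $E_\lambda^*=\{s_1<s<s_\lambda\}$ have the same area. The sets $E_\lambda\setminus E_\lambda^*$ and $E_\lambda^*\setminus E_\lambda$ have a common area $v_\lambda$, and they lie on opposite sides of the circle $\{s=s_\lambda\}$. On each of them, the integral of $|s-s_\lambda|$ is at least $v_\lambda^2/(4\pi)$. Hence
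\[
I(f)-I(\Ord_Af)\ge\frac1{2\pi}\int_{-M}^Mv_\lambda^2\,d\lambda,\qquad\|f-\Ord_Af\|_1=2\int_{-M}^Mv_\lambda\,d\lambda .
\]
The Cauchy--Schwarz inequality completes the proof.
\end{proof}

\end{document}
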